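\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Large planar solutions for the Debye--Yukawa potential]
{The Cauchy problem for the inhomogeneous non-cutoff Boltzmann equation with Debye--Yukawa potential and large planar data}
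\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the spatially inhomogeneous Boltzmann equation with the exact collision kernel of the repulsive Debye--Yukawa (screened Coulomb) potential, with no cutoff in the angle or in the relative speed. We prove that every nonnegative Schwartz datum depending on one periodic space variable and three velocity variables generates a unique global smooth solution. There is no smallness assumption, and vacuum is allowed. Earlier large-data regularity theorems in this geometry need an angular cutoff and a cross section that stays bounded at low speeds. The Debye--Yukawa kernel has neither property. The proof couples a De Giorgi iteration on the level sets of $\log f$ with an interaction functional for the particles in those level sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the spatially inhomogeneous Boltzmann equation in planar symmetry,
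\begin{equation}\label{BE}
\left\{
\begin{array}{l}
\partial_tf+v_1\partial_xf=Q(f,f),\\
f|_{t=0}=f_0,
\end{array}\right.
\end{equation}
for a density $f(t,x,v)\ge0$ with $t\ge0$, $x\in\T=\R/\mathbb Z$ and $v\in\R^3$. The collision operator is
\[
Q(g,f)(v)=\int_{\R^3}\int_{\Sp}B(r,\theta)\,(g_*'f'-g_*f)\,d\sigma\,dv_*,
\]
where $f'=f(v')$, $g_*=g(v_*)$, $g_*'=g(v_*')$, and
\[
z=v-v_*,\quad r=|z|,\quad \cos\theta=\frac zr\cdot\sigma,\quad
v'=\frac{v+v_*+r\sigma}2,\quad v_*'=\frac{v+v_*-r\sigma}2 .
\]
The particles repel each other through the Debye--Yukawa potential $U(\varrho)=e^{-\varrho}/\varrho$. In suitable units, a collision with impact parameter $b$ and relative speed $r$ has deflection angle
\begin{equation}\label{angle}
\theta(b,r)=\pi-2\int_R^\infty\frac{b\,d\varrho}{\varrho^2\sqrt{1-b^2/\varrho^2-U(\varrho)/r^2}},
\end{equation}
where $R$ is the zero of the expression under the root. The kernel is
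\begin{equation}\label{kernel}
B(r,\theta)=\frac{r\,b}{\sin\theta\,|\partial_b\theta|}.
\end{equation}
Any other coupling constant, screening length, period or Knudsen number reduces to this case by rescaling $t,x,v$ and $f$.

The force has infinite range, so $\int B\,d\sigma=\infty$ for every $r$. Fast particles scatter as in a Coulomb field. Slow particles cannot come closer than about $2\log(1/r)$, and they scatter like hard spheres of that diameter. Thus the momentum transfer cross section is unbounded:
\begin{equation}\label{logsq}
\Sigma(r)=\frac1r\int_{\Sp}B\,(1-\cos\theta)\,d\sigma\asymp\log^2(1/r)\qquad(r\to0).
\end{equation}

Non-cutoff equations are well understood near a Maxwellian. Global solutions were constructed by Gressman--Strain \cite{GS} and Alexandre--Morimoto--Ukai--Xu--Yang \cite{AMUXY}. For the one-dimensional model of Kac, Lerner--Morimoto--Pravda-Starov--Xu \cite{LMPX} proved Gevrey and Gelfand--Shilov regularity of small solutions. Cao--Li--Xu--Xu \cite{CLXX} extended this to small data in a critical Besov space, and sharper indices were later found in \cite{CLX,CCX}. For the Debye--Yukawa potential, regularity was studied in \cite{MUXY,GL,BHRV,TW}. Those works treat the spatially homogeneous equation, with a model kernel that does not depend on $r$.

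The question behind this theory is whether smoothness persists when the data are not small. Alexandre--Villani \cite{AV} constructed global renormalized solutions with a defect measure. Imbert--Silvestre \cite{IS} proved, for a range of power-law kernels, that solutions stay smooth as long as the hydrodynamic fields are under control. Blow-up is now known in three space dimensions for very hard kernels \cite{BCG,JSW}. For the Landau--Fermi--Dirac equation, where the exclusion principle bounds $f$, Golding--Henderson \cite{GH} obtained global smooth solutions.

In one space dimension there is an additional tool, the interaction functional of Bony \cite{Bony}, which Cercignani \cite{Ce} adapted to the Boltzmann equation. Biryuk--Craig--Panferov \cite{BCP} and Wynter \cite{Wy} used it to construct large strong solutions for bounded kernels vanishing near $r=0$. The closest result to ours is the recent theorem of Zhu \cite{Zhu}, who proved global well-posedness of \eqref{BE} for hard spheres. Zhu also points out a scaling obstruction for kernels $r^\gamma$ with $\gamma<1$. Its origin is that a layer with mass $\mu$ and velocity spread $r$ has optical thickness $\mu\Sigma(r)$. If $\Sigma$ is bounded, the entropy bound makes every narrow layer transparent. If $\Sigma$ is unbounded, a cold layer of arbitrarily small mass can be opaque. By \eqref{logsq}, this happens for the Debye--Yukawa potential.

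We show that nevertheless no singularity forms. Let $\mathcal S$ be the space of smooth functions on $\T\times\R^3$ all of whose derivatives decay faster than any power of $\jb v=(1+|v|^2)^{1/2}$.

\begin{theorem}[{\bf Main Theorem}]\label{Main}
Let $B$ be given by \eqref{angle}--\eqref{kernel}. For every $0\le f_0\in\mathcal S$, the Cauchy problem \eqref{BE} has a unique nonnegative solution $f\in C^\infty([0,\infty);\mathcal S)$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(1)] We know of no earlier unconditional large-data regularity theorem for the inhomogeneous classical Boltzmann equation with the kernel of an infinite-range potential.
\item[(2)] The proof uses no lower bound on the density or the temperature. The potential enters only through Lemma \ref{L-kernel}.
\item[(3)] The exponent $2$ in \eqref{logsq} is the largest that our iteration allows. We do not treat inverse power laws or the Kac equation of \cite{CLXX}, for which $\Sigma$ grows like a power of $1/r$. We also claim neither bounds uniform in time nor smoothing of rough data.
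\end{itemize}
\end{remark}

The proof has two parts. First, all Sobolev norms of $f$ are bounded by powers of $\sup f$. Second, suppose that the Lipschitz norm of $f$ is at most $e^K$. The relevant cross sections are then $O(K^2)$, while the entropy only bounds the mass of $\{\log f>\delta K\}$ by $O(1/K)$. This set may therefore be opaque. However, if the entropy is truncated gradually, over a range of $\log f$ of length $\Delta\asymp K$, then the $H$-theorem survives up to an error of relative size $\Delta^{-2}$, which cancels the factor $K^2$. The error is controlled by the number of crossings between particles in the level set. We count these crossings at the cost of a factor $K$, which is cancelled by the small mass. The resulting recursion closes on every time interval with small entropy dissipation.

Several ingredients come from earlier work. The interaction functional, and the use of dissipation to recover the transverse relative velocity, are taken from \cite{Bony,Ce,Zhu}. Our weight $z_1/|z|$ is modelled on interaction Morawetz estimates \cite{CKSTT}. De Giorgi's method was applied to the Boltzmann equation in \cite{AMSY}, and with truncated entropies to the Landau equation in \cite{GGIV}. We also use versions of the cancellation lemma \cite{ADVW}, of the regularity of the gain term \cite{Lions}, and of velocity averaging \cite{GLPS} proved by a multiplier \cite{JLT}. We prove the versions that we need.

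Section \ref{S2} contains the estimates on the collision operator. Section \ref{S3} introduces approximate solutions and bounds their derivatives in terms of their supremum. Section \ref{S4} bounds the supremum and proves Theorem \ref{Main}. Section \ref{S5} is an appendix on the scattering integral and on some classical inequalities.

\section{Analysis of the Debye--Yukawa collision operator}\label{S2}

In this section functions depend on $v$ only. Put
\[
\nu_0(r)=\frac r{(1+r)^4},\qquad \ell(r)=\log\Big(2+\frac1r\Big).
\]
The following lemma is proved in Section \ref{S5}.

\begin{lemma}\label{L-kernel}
One has
\begin{equation}\label{K0}
\sup_{r>0}\int_{\Sp}B\,r\theta\,d\sigma<\infty .
\end{equation}
There are kernels $B^\varepsilon(r,\theta)\ge0$, $0<\varepsilon\le1$, which increase to $B$ as $\varepsilon\downarrow0$ and satisfy $\sup_r\int B^\varepsilon d\sigma<\infty$, with the following property. For every $0<\theta_0\le1$ one can write $B^\varepsilon=B_1+B_2$, where $B_1,B_2\ge0$, $B_2$ vanishes for $\theta>\theta_0$, and
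\begin{gather}
B_1\le C\nu_0(r)\ell(r)^2,\qquad \int B_2\,\theta^\delta d\sigma\le C_\delta(1+r)\quad(0<\delta\le 1),\label{K1}\\
C^{-1}\nu_0(r)\le\nu(r):=\int B_2\,\theta^2d\sigma\le C\nu_0(r)\log(2+r),\label{K2}\\
\iint B_2(\phi'-\phi)\,d\sigma\,dv=(S*\phi)(v_*),\qquad |S(z)|\le C_0\,\nu(|z|),\label{K3}
\end{gather}
for a radial function $S$. The constants $C,C_\delta$ may depend on $\theta_0$, but not on $\varepsilon$. The constant $C_0$ is absolute.
\end{lemma}

Until Section \ref{S4-2}, $Q=Q_1+Q_2$ denotes the operator with kernel $B^\varepsilon=B_1+B_2$. Constants $C,c$ are independent of $\varepsilon$ and may depend on $\theta_0$. The constants $C_0,c_0,C_1$ are absolute. Lemma \ref{L-kernel} implies that $B_1$ and $S$ are bounded, and that
\begin{equation}\label{K4}
\nu(r)\le C\min(r,\jb r^{-2}),\qquad \int B^\varepsilon r^2\theta^2d\sigma\le C\jb r^{-3/4}.
\end{equation}

The four velocities of a collision form a rectangle. With $\sn=\sin\frac\theta2$ and $\cs=\cos\frac\theta2$,
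\begin{equation}\label{rect}
\begin{gathered}
v'=v+r\sn\,e,\qquad v_*'=v+r\cs\,\bar e,\qquad v_*=v'+r\cs\,\bar e,\\
dv_*\,d\sigma=8\pi^2r^2dr\,\sin\theta\,d\theta\,d(e,\bar e),
\end{gathered}
\end{equation}
where $d(e,\bar e)$ is the rotation invariant probability measure on orthonormal pairs. We define
\[
\cE_g(u)=\iiint B_2\,g_*(u'-u)^2,\qquad
\cN(h,g)=\iint\nu(r)\,h\,g_*,\qquad
\cX(h,g)=\iint\frac{z_1^2}{|z|}\,h\,g_* ,
\]
with integration in $d\sigma\,dv_*\,dv$ or $dv_*\,dv$. Throughout this section $f$ is a positive Schwartz function, and
\[
f_{[k]}=f\one_{\{f>e^k\}},\qquad u_k=(\sqrt f-e^{k/2})_+,\qquad F=ff_*,\qquad
D=\iiint B^\varepsilon(\sqrt{F'}-\sqrt F)^2 .
\]

We begin with the grazing part $B_2$. Given $u$, $v_*$ and $r$, write $V(\omega)=u(v_*+r\omega)$ for $\omega\in\Sp$, and let $\|\cdot\|$ be the norm of $L^2(\Sp)$. Let $\Pi_n$ be the projection onto spherical harmonics of degree $n$, and put $\Pi_<=\sum_{n<1/\theta_0}\Pi_n$. Finally, set
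\[
a_r(\lambda)=\int B_2\min(1,\lambda^2\theta^2)\,d\sigma .
\]

\begin{lemma}\label{L-coer}
There is an absolute $c_0>0$ such that, for $0\le g\in L^1$ and real $u\in L^2$,
\begin{align}
\cE_g(u)&\ge c_0\int g_*\int_0^\infty\sum_{n\ge1}a_r(n)\|\Pi_nV\|^2\,r^2dr\,dv_*,\label{coer1}\\
\cN(u^2,g)&\le c_0^{-1}\theta_0^2\,\cE_g(u)+\int g_*\int_0^\infty\nu(r)\|\Pi_<V\|^2\,r^2dr\,dv_* .\label{coer2}
\end{align}
\end{lemma}

\begin{proof}
Fix $v_*,r,\theta$ and let $v=v_*+r\omega$. Then $v'=v_*+r\cs\,\omega'$, where $\omega'$ runs uniformly over the circle $\omega\cdot\omega'=\cs$. The mean over this circle is a self-adjoint operator $\mathsf P$ on $L^2(\Sp)$, with eigenvalue $P_n(\cs)$ in degree $n$. Here $P_n$ is the Legendre polynomial. Put $\tilde V(\omega')=u(v_*+r\cs\,\omega')$. Averaging $(u'-u)^2$ over the circle and integrating in $\omega$ gives
\[
\|V\|^2-2(\mathsf PV,\tilde V)+\|\tilde V\|^2\ge\|V\|^2-\|\mathsf PV\|^2=\sum_n(1-P_n(\cs)^2)\|\Pi_nV\|^2 .
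\]
Now \eqref{coer1} follows from \eqref{Leg}. Since $\theta\le\theta_0$ on the support of $B_2$, we have $a_r(n)\ge\theta_0^{-2}\nu(r)$ for $n\ge1/\theta_0$. This gives \eqref{coer2}.
\end{proof}

The next lemma bounds the collision rate of a level set with all particles in terms of its crossings with itself.

\begin{lemma}\label{L-Nash}
For every $k$,
\[
\cN(f_{[k+1]},f)\le14c_0^{-1}\theta_0^2\,\cE_f(u_k)+C\cX(f_{[k]},f_{[k]}).
\]
\end{lemma}

\begin{proof}
Apply \eqref{coer2} with $u=u_k$ and $g=f$, and use $\|\Pi_<V\|\le C\|V\|_{L^1}$. Let $0<\eta<1$. If $f_*>e^k$, we use
\[
\|V\|_{L^1}^2\le C\eta\|V\|^2+C\eta^{-2}\int\omega_1^2V^2d\omega,\qquad \nu(r)\omega_1^2\le C z_1^2/|z| .
\]
If $f_*\le e^k$, put $\tilde v=v_*+r\tilde\omega$. By the Cauchy--Schwarz inequality,
\[
f_*\|V\|_{L^1}^2\le f_*\iint V(\omega)^2\one_{\{f(\tilde v)>e^k\}}d\omega\,d\tilde\omega
\le C\eta f_*\|V\|^2+\iint_{|\tilde\omega_1-\omega_1|>\eta}V(\omega)^2f_{[k]}(\tilde v)\,d\omega\,d\tilde\omega .
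\]
In the last term take $v=v_*+r\omega$ as the variable in place of $v_*$, so that $\tilde v=v+r(\tilde\omega-\omega)$. Write $\tilde\omega-\omega=te$ with $|e|=1$. The direction $e$ is uniformly distributed and independent of $t$. On the domain of integration, $t>\eta$ and $|e_1|>\eta/2$. Since $\nu\le Cr$, the substitution $r\mapsto tr$ bounds the contribution of this term by $C\eta^{-6}\cX(u^2,f_{[k]})$. Altogether,
\[
\cN(u^2,f)\le c_0^{-1}\theta_0^2\cE_f(u)+C\eta\,\cN(u^2,f)+C\eta^{-6}\cX(u^2,f_{[k]}).
\]
Choose $C\eta\le\frac12$ and note that $\frac17f_{[k+1]}\le u^2\le f_{[k]}$.
\end{proof}

From now on $K\ge1$ is a parameter on which no constant depends, and
\[
r_0=e^{-20K},\qquad\psi(z)=\frac{z_1}{\sqrt{|z|^2+r_0^2}} .
\]

\begin{lemma}\label{L-Hardy}
For $0\le g\in L^1$, real $u\in L^2$ and $w\in\R^3$,
\[
\iiint B_2\,g_*u^2\big(\psi(v'-w)-\psi(v-w)\big)^2\le CK^2\big(\cE_g(u)+\cN(u^2,g)\big)+Cr_0\|g\|_{L^1}\|u\|_{L^2}^2 .
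\]
\end{lemma}

\begin{proof}
We have $|\psi(v'-w)-\psi(v-w)|\le C\min(1,\lambda\theta)$ with $\lambda=r/(|v-w|+r_0)$. So the integral in $\sigma$ contributes at most $Ca_r(\lambda)$. If $r\ge r_0^{-4}$, then $a_r(\lambda)\le Cr_0$ by \eqref{K4}.

If $r\le r_0^{-4}$, then $\lambda\le2^{j_0}$ for an integer $j_0\le CK$. Fix $v_*$ and $r$. Put $\Omega_0=\Sp$ and $\Omega_j=\{\omega:|v_*+r\omega-w|\le2^{1-j}r\}$ for $j\ge1$. Then $|\Omega_j|\le C4^{-j}$ and $a_r(\lambda)\le\sum_{j\le j_0}a_r(2^j)\one_{\Omega_j}$. Since $\|\Pi_nV\|_{L^\infty}\le\sqrt{2n+1}\,\|\Pi_nV\|$,
\begin{align*}
\int_{\Omega_j}V^2&\le C4^{-j}\|V\|^2+C4^{-j}\Big(\sum_{1\le n\le2^j}\sqrt n\,\|\Pi_nV\|\Big)^2+C\sum_{n>2^j}\|\Pi_nV\|^2\\
&\le C4^{-j}\|V\|^2+C(j+1)\sum_{n\ge1}\min(1,n^24^{-j})\|\Pi_nV\|^2 .
\end{align*}
By definition, $4^{-j}a_r(2^j)\le\nu(r)$ and $\min(1,n^24^{-j})\,a_r(2^j)\le a_r(n)$. Multiply by $a_r(2^j)$, sum over $j\le j_0$, and use \eqref{coer1}.
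\end{proof}

We turn to $B_1$. The dangerous collisions are those in which an outgoing velocity carries the largest value of $f$. They are measured by
\[
\cT_k=\iiint_{\{f'>e^k,\ f'\ge f\ge f_*\}}\nu_0(r)\,ff_*\,(1+d)^4,\qquad d=\log\frac{f'}{f_*}.
\]

\begin{lemma}\label{L-tri}
One has $\cT_k\le C\cN(f_{[k]},f)$. Moreover, for $0<\eta\le\frac12$ and $k'=k-8\log(1/\eta)$,
\[
\cT_k\le C\eta\,\cN(f_{[k]},f)+C\eta^{-7}\cX(f_{[k']},f_{[k']}).
\]
\end{lemma}

\begin{proof}
Use the variables $(v',r,\sn,e,\bar e)$ of \eqref{rect}, with $\sin\theta\,d\theta=4\sn\,d\sn$. Put
\[
H_1=\sn^4f_{[k]}(v')f(v),\qquad H_2=\cs^4f_{[k]}(v')f(v_*).
\]
The function $\nu_0(r)/r$ decreases. Hence the substitutions $r\mapsto r\sn$ and $r\mapsto r\cs$ give, for each fixed $\sn$,
\begin{equation}\label{tri1}
\int\nu_0(r)H_i\,r^2dr\,d(e,\bar e)\,dv'\le C\cN(f_{[k]},f),\qquad i=1,2 .
\end{equation}
On the domain of $\cT_k$ we have $ff_*=\sn^{-4}e^{-d}H_1$ and $ff_*\le\cs^{-4}H_2$. For $\sn\ge\frac12$ we use the first relation. For $\sn\le\frac12$ we take their geometric mean with weights $\frac14,\frac34$. In both cases
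\[
ff_*(1+d)^4\le C\sn^{-1}e^{-d/8}(H_1+H_2).
\]
With \eqref{tri1}, this proves the first assertion. It also shows that each of the sets
\[
\{d\ge8\log(1/\eta)\},\qquad\{\min(\sn,\cs)\le\eta\},\qquad\{|e_1|\le\eta,\ |\bar e_1|\le\eta\}
\]
contributes at most $C\eta\,\cN(f_{[k]},f)$. For the third set, note that $H_1$ does not depend on $\bar e$. Given $e$ with $|e_1|\le\frac12$, the event $|\bar e_1|\le\eta$ has probability at most $C\eta$. The same holds for $H_2$ with $e$ and $\bar e$ exchanged.

Outside these three sets, $f\ge f_*>e^{k'}$ and
\[
ff_*(1+d)^4\le C\eta^{-7}(e_1^2H_1+\bar e_1^2H_2).
\]
The same substitutions, with $\nu_0\le r$, bound this part by $C\eta^{-7}\cX(f_{[k']},f_{[k']})$.
\end{proof}

In the last two lemmas we assume
\begin{equation}\label{boundK}
\|f\|_{L^\infty}\le e^K,\qquad\|f\|_{L^1}\le e^K .
\end{equation}
We shall use that
\begin{equation}\label{small-r}
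\ell(r)^2\le CK^2\quad\text{for }r\ge r_0,\qquad\iiint_{r\le r_0}\nu_0\ell^2f\,e^K\le Cr_0^3e^{2K}\le Cr_0 .
\end{equation}
Given $k$ and $\Delta\ge1$, define the truncated entropy $\Phi$ by
\begin{equation}\label{Phi}
\chi(l)=\min\Big(1,\frac{(l-k)_+}\Delta\Big),\qquad G(l)=\int_{-\infty}^l\chi^2,\qquad\Phi(f)=\int_0^fG(\log y)\,dy .
\end{equation}

\begin{lemma}\label{L-ent}
Under \eqref{boundK},
\[
\int Q(f,f)\,G(\log f)\,dv\le-\cE_f(u_{k+\Delta})+C_0\cN(f_{[k]},f)+C\frac{K^2}{\Delta^2}\cT_k+Cr_0 .
\]
\end{lemma}

\begin{proof}
Write $l=\log f$, and similarly $l',l_*,l_*'$. Let $\Psi(f)=\int_0^f\chi(\log y)^2dy$, so that $0\le\Psi(f)\le f_{[k]}$. Then
\[
f\,(G(l')-G(l))=\Psi(f')-\Psi(f)-\Gamma,\qquad\Gamma=\int_f^{f'}\chi(\log y)^2\Big(1-\frac fy\Big)dy .
\]
Put $a=\max(f,e^{k+\Delta})$ and $a'=\max(f',e^{k+\Delta})$. Keeping only $y\ge e^{k+\Delta}$ in the integral, we get
\[
\Gamma\ge a'-a-a\log(a'/a)\ge(\sqrt{a'}-\sqrt a)^2=(u_{k+\Delta}'-u_{k+\Delta})^2 .
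\]
By \eqref{K3}, the contribution of $Q_2$ is therefore bounded by the first two terms.

The contribution of $Q_1$ is $\frac14\iiint B_1P$, where
\[
P=(F-F')\big(G(l')+G(l_*')-G(l)-G(l_*)\big).
\]
It is at most $C\iiint\nu_0\ell^2P_+$. By the symmetries of this last integral we may assume $F>F'$, $l\ge l_*$ and $l'\ge l_*'$. If $l\ge l'$, then $P\le0$, because $G$ is convex and nondecreasing and $l+l_*>l'+l_*'$. If $l<l'\le k$, then $P=0$.

There remains the case $l'>\max(l,k)$, which lies in the domain of $\cT_k$. Put
\[
\alpha=l'-l\in(0,d],\qquad\lambda=\min\Big(1,\log\frac F{F'}\Big),\qquad\chi_0=\chi(l_*-\alpha-1),\qquad h=\frac{2d+1}\Delta .
\]
Then $F-F'\le\lambda F$ and $l_*'\le l_*-\alpha-\lambda$. Also $\chi\le\chi_0+h$ on $[l,l']$, and $\chi\ge\chi_0$ on $[l_*-\alpha-\lambda,l_*]$. Hence
\begin{align*}
P_+&\le\lambda F\big(\alpha(\chi_0+h)^2-(\alpha+\lambda)\chi_0^2\big)_+
\le F\big(2\alpha h\lambda\chi_0-\lambda^2\chi_0^2+\alpha h^2\big)_+\\
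&\le F(\alpha^2+\alpha)h^2\le C\Delta^{-2}ff_*(1+d)^4 .
\end{align*}
Since $f_*(1+d)^4\le Cf'\le Ce^K$, the lemma follows from \eqref{small-r}.
\end{proof}

Let $\zeta_k(f)$ equal $0$ for $f\le e^{k+1}$, equal $1$ for $f\ge e^{k+2}$, and be affine in $\sqrt f$ in between.

\begin{lemma}\label{L-cost}
Under \eqref{boundK}, for every $w\in\R^3$,
\[
\Big|\int Q(f,f)\,\zeta_k(f)\,\psi(v-w)\,dv\Big|^2\le CD\,\Big(K^2\cE_f(u_k)+K^2\cN(f_{[k]},f)+e^{-18K}\Big).
\]
\end{lemma}

\begin{proof}
Let $\zeta=\zeta_k(f)$ and $\phi=\zeta\,\psi(v-w)$. The integral equals $\frac12\iiint B^\varepsilon(F'-F)(\phi-\phi')$. Its square is at most $D\iiint B^\varepsilon F(\phi'-\phi)^2$.

For $B_1$, the factor $(\phi'-\phi)^2$ is at most $4$. It vanishes unless $\max(f,f_*)>e^k$ or $f'>e^k\ge\max(f,f_*)$. By \eqref{small-r} and Lemma \ref{L-tri},
\[
\iiint B_1F(\phi'-\phi)^2\le CK^2\big(\cN(f_{[k]},f)+\cT_k\big)+Cr_0\le CK^2\cN(f_{[k]},f)+Cr_0 .
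\]
For $B_2$, we claim that $f(\zeta'-\zeta)^2\le C(u_k'-u_k)^2$. If $f\le e^{k+4}$, this follows from $|\zeta'-\zeta|\le Ce^{-k/2}|u_k'-u_k|$. If $f>e^{k+4}$ and $\zeta'\ne\zeta$, then $u_k-u_k'\ge\frac12\sqrt f$. This proves the claim. Since also $f\zeta^2\le7u_k^2$,
\[
f(\phi'-\phi)^2\le C(u_k'-u_k)^2+Cu_k^2\big(\psi(v'-w)-\psi(v-w)\big)^2 .
\]
Lemma \ref{L-Hardy} completes the proof.
\end{proof}

\section{The approximate solutions and their regularity}\label{S3}

\subsection{Local existence of approximate solutions}
Consider \eqref{BE} with the kernel $B^\varepsilon$ and the datum $f_0+\varepsilon e^{-\jb v}$. Let $\|f\|_{m,n}=\sum_{|\alpha|\le m}\|\jb v^n\partial^\alpha f\|_{L^1_{x,v}}$. The total collision rate is bounded, $Q$ obeys the Leibniz rule in $(x,v)$, and $W^{1,1}(\T)\subset L^\infty(\T)$. So $Q$ is a bounded bilinear map for each of these norms with $m\ge2$, and
\[
\|Q(f,f)\|_{m,n}\le C_{\varepsilon,m,n}\|f\|_{m,n}\|f\|_{m,0},\qquad
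\|Q(f,f)\|_{m+1,0}\le C_{\varepsilon,m}\|f\|_{m+1,0}\|f\|_{m,0}.
\]
The usual iteration, with the loss term treated implicitly, gives a nonnegative solution $f\in C^\infty([0,T_\varepsilon);\mathcal S)$. It can be continued as long as $\|f\|_{2,0}$ stays bounded. On compact time intervals the loss rate is bounded, so $f$ is bounded below by a positive multiple of $e^{-\jb v}$. This justifies the computations below.

Fix $T\ge1$. From now on constants may depend on $T$ and $f_0$, and all times lie in $[0,\min(T,T_\varepsilon))$. Put $\rho=\int f\,dv$. The conservation laws and the $H$-theorem give
\begin{equation}\label{H}
\iint f(t)\big(\jb v^2+\log_+f(t)\big)\,dv\,dx+\int_0^t\!\!\int_\T D\,dx\,dt'\le C .
\end{equation}
The main result of this section is a polynomial bound in terms of
\[
\Lambda=\Lambda(t)=2+\sup_{[0,t]}\|f\|_{L^\infty_{x,v}} .
\]

\begin{proposition}\label{P-reg}
For each $m\ge4$ there is $N_m\ge1$, depending only on $m$, such that
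\[
\sup_{[0,t]}\big(\|f\|_{H^m(\T\times\R^3)}+\|\rho\|_{L^\infty}\big)\le C_m\Lambda(t)^{N_m}.
\]
\end{proposition}

\subsection{Moments in the velocity variable}
Let $\varsigma$ be the periodic function equal to $\frac12-x$ on $(0,1)$, so that $\varsigma'=\delta_0-1$. Suppose that $(\partial_t+v_1\partial_x)g=q$, and let $\Theta=\Theta(v,w)$. Integration by parts gives Bony's identity
\begin{equation}\label{Bony}
\begin{split}
\int(v_1-w_1)\Theta\,g(x,v)g(x,w)
={}&\frac d{dt}\int\varsigma(x-y)\Theta\,g(x,v)g(y,w)+\int(v_1-w_1)\Theta\,g(x,v)g(y,w)\\
&-\int\varsigma(x-y)\Theta\,\big(q(x,v)g(y,w)+g(x,v)q(y,w)\big).
\end{split}
\end{equation}
Each integral is over all positions and velocities that appear in it.

\begin{lemma}\label{L-mom}
For $n\in\frac12\mathbb N$, one has $M_n:=\sup_{[0,t]}\iint\jb v^nf\le C_n\Lambda^{2n}$.
\end{lemma}

\begin{proof}
The azimuthal mean of $v'-v$ is $-\sn^2z$. So Taylor's formula and \eqref{K4} give
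\begin{equation}\label{weak}
\Big|\int Q(f,f)\phi\,dv\Big|\le C\iint_{|v_*|\le|v|}\jb r^{-3/4}ff_*\sup_{|w|\le2|v|}|\nabla^2\phi(w)| .
\end{equation}
Put
\[
\mathcal K_n=\int_0^t\!\!\int_\T\iint_{|v_*|\le|v|}\jb r^{-3/4}\jb v^nff_*,\qquad
\mathcal Y_n=\int_0^t\!\!\int_\T\iint z_1^2\jb v^nff_* .
\]
By \eqref{weak}, $M_{n+2}\le C+C\mathcal K_n$. Next use \eqref{Bony} with $g=f$ and $\Theta=\jb v^n(v_1-w_1)$. The collision term in $w$ vanishes, and the one in $v$ is bounded by \eqref{weak}. Hence $\mathcal Y_n\le C+C\mathcal K_n$. For $n=0$ both collision terms vanish, so $\mathcal Y_0+M_2\le C$.

Split $\mathcal K_{n+1/2}$ according to whether $|z_1|\ge\jb v^{1/4}$ or not. The integral of $\jb z^{-3/4}$ over $\{|z_1|\le\jb v^{1/4},\ |z|\le2|v|\}$ is at most $C\jb v^{3/2}$. Therefore
\[
\mathcal K_{n+1/2}\le\mathcal Y_n+C\Lambda M_{n+2}.
\]
Thus $\mathcal K_{1/2}\le C\Lambda$ and $\mathcal K_{n+1/2}\le C\Lambda(1+\mathcal K_n)$. The lemma follows by induction.
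\end{proof}

\subsection{Energy estimates in Sobolev space}
Let $A_{e,\varrho}g(v)$ be the mean of $g$ over the circle with centre $v$ and radius $\varrho$ orthogonal to $e$. Let $\mathsf D_ag=g(\cdot+a)-g$ and $\nu_1(z)=\int B_1d\sigma$. Put $d\lambda_i=8\pi^2r^2B_i\sin\theta\,dr\,d\theta\,de$, where $de$ is the uniform probability measure on $\Sp$. By \eqref{rect} and \eqref{K3},
\begin{equation}\label{Carl}
\begin{split}
Q_2(g,h)&=\int A_{e,r\cs}g\;\mathsf D_{r\sn e}h\,d\lambda_2+h\,(S*g),\\
Q_1(g,h)+h\,(\nu_1*g)&=\int A_{e,r\cs}g\;h(v+r\sn e)\,d\lambda_1=\int A_{e,r\sn}h\;g(v+r\cs e)\,d\lambda_1 .
\end{split}
\end{equation}

\begin{proof}[Proof of Proposition \ref{P-reg}]
In this proof $\theta_0$ is an absolute constant with $C_0c_0^{-1}\theta_0^2\le1$. Let $(\chi_j)_{j\ge0}$ be a smooth dyadic partition of unity in $v$, with $\jb v\asymp2^j$ on the support of $\chi_j$. Put $f_j=\chi_jf$ and
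\[
Y=\sup_{[0,t]}\|f\|_{H^m},\qquad
Z=\sup_j2^{10mj}\|\jb{D_v}^{-1/2}f_j\|_{L^2(0,t;H^m)},\qquad W=2+Y+Z .
\]
These quantities are finite. We write $A\lessapprox A'$ if for every $\delta>0$ one has $A\le C\Lambda^NW^\delta A'$. Here $N$ depends only on $\delta$, $m$ and the exponent $n$ below, and $C,N$ are independent of the dyadic indices. We shall show that $W\lessapprox W^{1-c}$ for some $c=c(m)>0$.

We have $\|f_j\|_{W^{1,\infty}}\le CW$, hence $\|f_j\|_{L^\infty}\le C\|f_j\|_{L^1}^{1/5}W^{4/5}$. Interpolating with $f\le\Lambda$ and using Lemma \ref{L-mom}, we get for every $n$
\begin{equation}\label{decay}
\|f_j\|_{L^\infty}+\|f_j\|_{L^2}\lessapprox2^{-nj},\qquad\|\rho\|_{L^\infty}\lessapprox1 .
\end{equation}
For $|\alpha|=m$, the function $h=\partial^\alpha f$ solves
\begin{equation}\label{eq-h}
(\partial_t+v_1\partial_x)h=\mathcal Lh+\mathcal R-[\partial^\alpha,v_1\partial_x]f,\qquad
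\mathcal Lh=Q_2(f,h)-h\,(\nu_1*f),
\end{equation}
where $\mathcal R=\partial^\alpha Q(f,f)-\mathcal Lh$. The commutator is bounded in $L^2$ by $C\|f\|_{H^m}$.

\smallskip\noindent
\emph{Step 1: the remainder.} We claim that
\begin{equation}\label{rem}
\|\mathcal R\|_{L^2_{t,x,v}}\lessapprox Z^{1/m}W^{1-1/m}.
\end{equation}
Convolution with a radial function is a superposition of the means $A_{e,r}$. In the gain term of $Q_1$, formula \eqref{Carl} lets us put the mean on either factor. So $\mathcal R$ is a finite combination of terms
\[
\int(\partial^\beta A_{e,\varrho}f)\,(\partial^{\alpha-\beta}\mathsf Tf)\,d\lambda,\qquad\beta\ne0,
\]
of two kinds. In the first, $d\lambda=d\lambda_2$, $\varrho=r\cs$ and $\mathsf T=\mathsf D_{r\sn e}$. In the second, $|d\lambda|\le Cr^2\sin\theta\,dr\,d\theta\,de$, $\varrho\in\{r,r\sn,r\cs\}$, and $\mathsf T$ is a translation or the identity.

Replace the two copies of $f$ by $f_i$ and $f_j$. Then only $r\le C2^{i+j}$ contributes. With $\gamma=|\beta|/m\ge1/m$, H\"older's inequality and \eqref{GN} bound the $L^2_{x,v}$ norm of the integrand by
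\[
C\Lambda\,\|A_{e,\varrho}f_i\|_{H^m}^\gamma\,\|\mathsf Tf_j\|_{L^\infty}^\gamma\,Y^{1-\gamma}.
\]
For the first kind we use $\|\mathsf Tf_j\|_{L^\infty}\le C\|f_j\|_{L^\infty}^{1-\delta}(r\theta W)^\delta$, so that the integral in $\theta$ is controlled by \eqref{K1}. For the second kind, $(1+\varrho^{-1})^{1/2}$ is integrable against $d\lambda$ on bounded ranges of $r$. By \eqref{circ} and \eqref{decay}, the $L^2_{t,x,v}$ norm of the term is
\[
\lessapprox2^{5(i+j)}\,(2^{-10mi}Z)^\gamma\,2^{-10j}\,Y^{1-\gamma}.
\]
Summing over $i$ and $j$ gives \eqref{rem}.

\smallskip\noindent
\emph{Step 2: velocity averaging.} Let $h_j=\chi_jh$ and $R_j=(\partial_t+v_1\partial_x)h_j$. Test $\chi_j\mathcal Lh$ against $\phi\in L^2_xH^1_v$, write $f=\sum f_i$, and move the difference operator in \eqref{Carl} off $h$. Again only $r\le C2^{i+j}$ contributes, and
\[
\|\mathsf D_{-r\sn e}(\chi_j\phi\,A_{e,r\cs}f_i)\|_{L^2}\le C(r\theta W)^\delta\|f_i\|_{L^\infty}^{1-\delta}\|\phi\|_{L^2_xH^1_v}.
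\]
Also $|S*f|+\nu_1*f\le C\rho$. With \eqref{decay} and \eqref{rem}, this gives
\[
\|R_j\|_{L^2_{t,x}H^{-1}_v}\lessapprox2^{5j}W .
\]
Let $(\xi,\eta)$ be dual to $(x,v)$, so that $\partial_t\hat h_j-\xi\partial_{\eta_1}\hat h_j=\hat R_j$. For $M\ge1$ put $a(\eta)=\arctan(\eta_1/M)\,\varphi(\eta/M^2)$, where $0\le\varphi\in C_c^\infty$ equals $1$ on the unit ball. Then
\[
\partial_{\eta_1}a\ge(2M)^{-1}\one_{\{|\eta|\le M\}}-CM^{-2}.
\]
Differentiate $\sum_{|\xi|\ge M^4}\xi^{-1}\int a|\hat h_j|^2d\eta$ in time and integrate over $(0,t)$. We obtain
\[
\|\one_{\{|\xi|\ge M^4,\,|\eta|\le M\}}\hat h_j\|_{L^2}^2\le CM^{-1}\big(Y^2+Y\|R_j\|_{L^2_{t,x}H^{-1}_v}\big).
\]
On $\{|\eta|>M\}$ we use $\jb\eta^{-1}\le M^{-1}$. On $\{|\xi|<M^4,\ |\eta|\le M\}$ we use $\|h_j\|_{H^{-m}}\lessapprox2^{-nj}$, which follows from \eqref{decay}. Hence, for every $n$ and uniformly in $M$,
\[
\|\jb{D_v}^{-1/2}h_j\|_{L^2_{t,x,v}}^2\lessapprox M^{-1}2^{5j}W^2+M^{8m}2^{-nj}.
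\]
Take $M=2^{30mj}W^{1/(8m)}$ and $n$ large. By interpolation and \eqref{decay}, we also have
\[
\|\partial^\alpha f_j-h_j\|_{L^2}\le C\sum_{|i-j|\le1}\|f_i\|_{H^{m-1}}\lessapprox2^{-nj}W^{1-1/m}.
\]
It follows that
\begin{equation}\label{Zgain}
Z\lessapprox W^{1-1/(16m)}.
\end{equation}

\smallskip\noindent
\emph{Step 3: the energy estimate.} At each $(t,x)$, \eqref{K3} and \eqref{coer2} give
\[
2\int h\,\mathcal Lh\,dv\le C_0\cN(h^2,f)-\cE_f(h)\le C_0\int f_*\int_0^\infty\nu\,\|\Pi_<V\|^2r^2dr\,dv_*,
\]
where $V=h(v_*+r\,\cdot)$. By \eqref{K4}, the range $r\ge W$ contributes at most $C\rho W^{-2}\|h\|_{L^2_v}^2$. By \eqref{sph} and \eqref{K2}, the range $r\le W$ contributes at most $C\Lambda\log^2W\,\|\jb{D_v}^{-1/2}h\|_{L^2_v}^2$.

Multiply \eqref{eq-h} by $h$, sum over $|\alpha|=m$, and use $\|f\|_{L^2}^2\le C\Lambda$. Gronwall's lemma and \eqref{rem} give
\[
Y^2\lessapprox1+Z^2+Z^{1/m}W^{2-1/m}.
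\]
With \eqref{Zgain}, this yields $W\lessapprox W^{1-1/(32m^2)}$. So $W$ is bounded by a constant times a power of $\Lambda$. The bound on $\rho$ follows from \eqref{decay}.
\end{proof}

\section{Pointwise bound and global existence}\label{S4}

\subsection{A priori estimates on level sets}
The key estimate says that, while little entropy is dissipated, $f$ stays below a small power of its Lipschitz bound.

\begin{proposition}\label{P-DG}
Let $0<\delta<1$. There are $0<\cD_*\le1$ and $K_*$, depending only on $\delta,T,f_0$, with the following property. Let $K\ge K_*$ and $J=[t_0,t_1]$, and suppose that
\[
\sup_J\big(\|f\|_{W^{1,\infty}}+\|\rho\|_{L^\infty}\big)\le e^K,\qquad f(t_0)\le e^{\delta K},\qquad
\cD:=\int_J\int_\T D\,dx\,dt\le\cD_* .
\]
Then $f\le e^{8\delta K}$ on $J$.
\end{proposition}

The kernel $B^\varepsilon$ does not depend on $\theta_0$, so we are free to choose $\theta_0$ anew. Under the hypotheses of the proposition, define
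\begin{gather*}
\mu(k)=\sup_J\iint f_{[k]},\qquad N(k)=\int_J\int_\T\cN(f_{[k]},f),\qquad E(k)=\int_J\int_\T\cE_f(u_k),\\
X(k)=\int_J\int_\T\cX(f_{[k]},f_{[k]}),\qquad y(k)=N(k)+\theta_0E(k).
\end{gather*}
All these functions are nonincreasing. By \eqref{H},
\begin{equation}\label{mass}
\mu(k)\le C/k\qquad(k>0).
\end{equation}

\begin{lemma}\label{L-rec}
Let $K$ be large, depending on $\theta_0,\delta,T,f_0$, and put $L=18\log K$. Then $y(\delta K+1)\le e^{2K}$. Moreover, for $k\ge\delta K$ and $1\le\Delta\le K$,
\begin{equation}\label{rec}
(y+\theta_0\Delta\mu)(k+3\Delta)\le C_1\theta_0\,y(k)+C\Big(\frac K\Delta\Big)^{16}\Big[K\mu\sqrt{\cD y}+\mu^{3/2}\Big](k-L)+e^{-8K},
\end{equation}
where $C_1$ is absolute.
\end{lemma}

\begin{proof}
Let $\Phi$ be as in \eqref{Phi}. Then $\Phi(f(t_0))=0$ and
\[
\Phi(f)\ge\tfrac12f\,G(\log f-1)\ge\tfrac12\Delta\,f_{[k+3\Delta]}.
\]
Integrating Lemma \ref{L-ent} in $t$ and $x$ gives
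\begin{equation}\label{R0}
\max\Big(\tfrac12\Delta\mu(k+3\Delta),\,E(k+\Delta)\Big)\le C_0N(k)+C\frac{K^2}{\Delta^2}\int_J\int_\T\cT_k+Cr_0 .
\end{equation}
Since $N\le Ce^K$ and $\cT_k\le C\cN(f_{[k]},f)$, the case $\Delta=1$ gives the first assertion.

Now use Lemma \ref{L-tri} with $\eta=c\Delta^2/K^2$ and $c$ small. The right side of \eqref{R0} is then at most
\[
(C_0+1)N(k)+C(K/\Delta)^{16}X(k-17\log K)+Cr_0 .
\]
By Lemma \ref{L-Nash}, $N(k+1)\le14c_0^{-1}\theta_0^2E(k)+CX(k)$. Together these give
\begin{equation}\label{R1}
(y+\theta_0\Delta\mu)(k+3\Delta)\le C_1\theta_0\,y(k)+C(K/\Delta)^{16}X(k-17\log K)+Cr_0,
\end{equation}
with $C_1=\max(14c_0^{-1},3C_0+3)$.

It remains to estimate $X$. For any level $k$, apply \eqref{Bony} with
\[
g=\int_0^f\zeta_k,\qquad q=\zeta_k(f)Q(f,f),\qquad\Theta=\psi(v-w).
\]
We have $\frac12f_{[k+3]}\le g\le f_{[k]}$ and $z_1^2/|z|\le2z_1\psi(z)+r_0$. The energy bound gives $\iint|v|g\le C\mu(k)^{1/2}$. So the first two terms on the right of \eqref{Bony}, integrated over $J$, are at most $C\mu(k)^{3/2}$. The two collision terms are equal, and we bound them by Lemma \ref{L-cost} and the Cauchy--Schwarz inequality in $(t,x)$. The result is
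\[
X(k+3)\le C\mu(k)^{3/2}+CK\mu(k)\sqrt{\cD\,y(k)}+Ce^{-9K}.
\]
Inserting this in \eqref{R1} proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-DG}]
Put $p=10/\delta$ and $A=40+40p$. Fix $\theta_0$ so that $C_1\theta_0\le\frac14e^{-3p}$. Constants now depend on $\delta$, and $K$ is large. By \eqref{mass}, $K\mu(k)\le C$ for $k\ge\delta K/2$. We use \eqref{rec} in four successive ranges of $k$.

\smallskip\noindent
\emph{Step 1: a polynomial bound.} With $\Delta=1$, \eqref{rec} gives
\[
y(k+3)\le\tfrac14e^{-3p}y(k)+K^{17}\big(1+\sqrt{y(k-L)}\big).
\]
Let $\bar y(k)=K^A\max(1,e^{2K-p(k-2\delta K)})$. By Lemma \ref{L-rec}, $y\le\bar y$ on $[\delta K+1,2\delta K]$. Also
\[
\bar y(k)\le e^{3p}\bar y(k+3),\qquad\bar y(k-L)\le K^{19p}\bar y(k+3),\qquad\bar y\ge K^A .
\]
So if $y\le\bar y$ at $k$ and at $k-L$, then
\[
y(k+3)\le\big(\tfrac14+2K^{17+10p-A/2}\big)\bar y(k+3)\le\bar y(k+3).
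\]
By induction $y\le\bar y$ on $[\delta K+1,\infty)$. In particular $y(3\delta K)\le K^A$.

\smallskip\noindent
\emph{Step 2: smallness.} Let $n=\lceil\log^2K\rceil$ and $\Delta_j=\delta K/(8j^2)$ for $1\le j\le n$. Then $\Delta_j\ge L$ and $\sum4\Delta_j\le\delta K$. Apply \eqref{rec} at the level $k+\Delta_j$ and use monotonicity:
\begin{equation}\label{rec2}
(y+\theta_0\Delta_j\mu)(k+4\Delta_j)\le\tfrac14y(k)+Cj^{32}\big[K\mu\sqrt{\cD y}+\mu^{3/2}\big](k)+e^{-8K}.
\end{equation}
Since $K\mu\le C$, the right side is at most $\frac12y(k)+Cj^{64}(\cD+K^{-1})$. Start from $k=3\delta K$ and use this for $j=n,n-1,\dots,1$, in that order. We get
\[
a_0:=(y+\theta_0\Delta_1\mu)(4\delta K)\le2^{-n}K^A+C(\cD+K^{-1})\sum_{j\ge1}2^{-j}j^{64}\le C(\cD+K^{-1}).
\]

\smallskip\noindent
\emph{Step 3: decay faster than any power of $K$.} For $1\le j\le n$ put
\[
a_j=(y+\theta_0\Delta_j\mu)(4\delta K+4\Delta_1+\dots+4\Delta_j).
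\]
At the level that defines $a_{j-1}$ we have $K\mu\le Cj^2a_{j-1}$. So \eqref{rec2} gives
\[
a_j\le\tfrac14a_{j-1}+Cj^{35}a_{j-1}^{3/2}+e^{-8K}.
\]
Choose $0<\gamma\le1$ with $Cj^{35}(2^{1-j}\gamma)^{1/2}\le\frac18$ for all $j\ge1$. By Step 2, $a_0\le\gamma$ if $\cD_*$ is small and $K$ is large. Also $e^{-8K}\le2^{-n-2}\gamma$ for large $K$. By induction $a_j\le2^{-j}\gamma$. Therefore the function $a=y+\theta_0\mu$ satisfies
\[
a(5\delta K)\le2^{-n}\le K^{-A}.
\]

\smallskip\noindent
\emph{Step 4: exponential decay.} With $\Delta=1$ again, \eqref{rec} gives
\[
a(k+3)\le\tfrac14e^{-3p}a(k)+K^{18}a(k-L)^{3/2}+e^{-8K}.
\]
Let $\bar a(k)=\max\big(e^{-7K},K^{-A}e^{-p(k-6\delta K)_+}\big)$. Then $a\le\bar a$ on $[5\delta K,6\delta K]$. If $a\le\bar a$ at $k$ and at $k-L$, then as in Step 1,
\[
a(k+3)\le\big(\tfrac14+K^{18+19p-A/2}+e^{-K}\big)\bar a(k+3)\le\bar a(k+3).
\]
By induction, $\theta_0\mu(7\delta K)\le\bar a(7\delta K)=e^{-7K}$.

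Suppose that $f>e^{8\delta K}$ at some point. By the Lipschitz bound, $f>e^{7\delta K}$ on a ball of radius $e^{-K}$ in $\T\times\R^3$ at the same time. Then $\mu(7\delta K)\ge ce^{-4K}$, which is a contradiction for large $K$.
\end{proof}

\subsection{Global existence and uniqueness}\label{S4-2}

\begin{proof}[Proof of Theorem \ref{Main}]
We first bound the approximate solutions. By Proposition \ref{P-reg} with $m=4$ and the Sobolev embedding,
\[
\sup_{[0,t]}\big(\|f\|_{W^{1,\infty}}+\|\rho\|_{L^\infty}\big)\le C_*\Lambda(t)^{N_4}.
\]
Take $\delta=1/(16(N_4+1))$ in Proposition \ref{P-DG}. Let $[t_0,t_1]$ be an interval on which $\cD\le\cD_*$, and suppose that
\[
\Lambda(t_1)>\max\big(4,\,C_*,\,e^{K_*},\,\Lambda(t_0)^{16}\big).
\]
Then the hypotheses of that proposition hold with $K=(N_4+1)\log\Lambda(t_1)$. Its conclusion gives $\Lambda(t_1)\le2+\Lambda(t_1)^{1/2}$, which is false. Hence $\Lambda(t_1)\le C\Lambda(t_0)^{16}$.

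By \eqref{H}, any interval $[0,t]$ is a union of at most $1+C/\cD_*$ such intervals. So $\Lambda(t)\le C$, uniformly in $\varepsilon$ and in $t<\min(T,T_\varepsilon)$. By Proposition \ref{P-reg}, Lemma \ref{L-mom} and interpolation, every seminorm of $f(t)$ in $\mathcal S$ is bounded in the same uniform way. As $T$ is arbitrary, $T_\varepsilon=\infty$.

Now write $Q^\varepsilon$ and $Q$ for the operators with kernels $B^\varepsilon$ and $B$. For $g,h$ in a bounded subset of $\mathcal S$ and every $n$,
\[
|g_*'h'-g_*h|\le C_n\,r\theta\,\jb v^{-n}\jb{v_*}^{-n}.
\]
By \eqref{K0} and the Leibniz rule, the maps $Q^\varepsilon$ and $Q$ are uniformly bounded from $\mathcal S\times\mathcal S$ to $\mathcal S$, and $Q^\varepsilon(g,h)\to Q(g,h)$ in $\mathcal S$. By the Arzel\`a--Ascoli theorem, a sequence of approximate solutions converges in $C([0,T];\mathcal S)$ for every $T$. The limit is a nonnegative solution of \eqref{BE}, and the equation makes it smooth in time.

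For uniqueness, let $f,g$ be two such solutions and put $h=f-g$. Then
\[
(\partial_t+v_1\partial_x)h=Q(f,h)+Q(h,g).
\]
Let $w=\jb v^4$, so that $|w'-w|\le Cr\theta\,ww_*$. We estimate with $Q^\varepsilon$, uniformly in $\varepsilon$, and then let $\varepsilon\to0$. By \eqref{K0},
\[
\int Q^\varepsilon(f,h)\operatorname{sgn}(h)\,w\,dv\le\iiint B^\varepsilon f_*|h|(w'-w)\le C\|wh\|_{L^1_v}.
\]
The terms $wQ_1(h,g)$ and $wg\,(S*h)$ are bounded in $L^1_v$ by $C\|wh\|_{L^1_v}$, because $B_1$ and $S$ are bounded. The rest of $wQ_2(h,g)$ has $L^1_v$ norm at most $\iiint B_2|h_*|\,|g'-g|\,w'$. On the support of $B_2$, every point $\bar v$ of the segment $[v,v']$ satisfies $|\bar v-v_*|\ge r/2$, hence $\jb v\le C\jb{\bar v}\jb{v_*}$. Therefore
\[
|g'-g|\,w'\le|(gw)'-gw|+g\,|w'-w|\le Cr\theta\,\jb v^{-4}w_* .
\]
By \eqref{K0}, this term is also at most $C\|wh\|_{L^1_v}$. Integration in $x$ and Gronwall's lemma give $h=0$.
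\end{proof}

\section{Appendix}\label{S5}

\subsection{The deflection angle}
Put
\[
\tau=\frac{R^2}{b^2}-1,\qquad q=\frac{(1+b)e^{-b}}{b\,r^2}.
\]
By the definition of $R$,
\begin{equation}\label{tau}
\frac\tau{1+\tau}=\frac{U(R)}{r^2}\le\frac{U(b)}{r^2}=\frac q{1+b}.
\end{equation}
The substitution $R/\varrho=y=\cos\alpha$ turns \eqref{angle} into
\begin{equation}\label{angle2}
\theta=2\int_0^{\pi/2}\Big(1-\frac1{\sqrt{1+\tau\Xi}}\Big)d\alpha,\qquad
\Xi(R,\alpha)=\frac{1-ye^{-R(1-y)/y}}{1-y^2}.
\end{equation}
The numerator of $\Xi$ lies between $1-e^{-(1+R)(1-y)}$ and $\min(1,(1+R)(1-y))$. The derivative $\partial_R\Xi=e^{-R(1-y)/y}/(1+y)$ decreases in $R$ and is at most $\Xi(0,\alpha)$. Hence
\begin{equation}\label{Xi}
\Xi\asymp\min(1+R,\alpha^{-2}),\qquad0\le(1+R)\,\partial_R\Xi\le\Xi .
\end{equation}
In this subsection, constants are absolute unless stated otherwise.

\smallskip\noindent
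\emph{Small angles.} If $q\le\frac12$, then $\tau(1+R)\le2$ by \eqref{tau}. Whenever $\tau(1+R)\le2$, we have $b\le R\le\min(2b,b+1)$, so $U(R)\asymp U(b)$. Then \eqref{tau}--\eqref{Xi} give
\begin{equation}\label{small}
q\asymp\tau(1+R),\qquad\theta\asymp\tau\sqrt{1+R}\asymp\frac q{\sqrt{1+b}} .
\end{equation}
In particular, $\theta\le Cq$ for all $b$ and $r$.

\smallskip\noindent
\emph{Dependence on $r$.} Fix $b$ and let a dot denote $r\partial_r$. From $R=b\sqrt{1+\tau}$ and $\tau=Re^{-R}/(br)^2$ we get
\[
\frac{\dot R}R=\frac\tau{2(1+\tau)}\,\frac{\dot\tau}\tau,\qquad
\Big(1+\frac{\tau(R-1)}{2(1+\tau)}\Big)\frac{\dot\tau}\tau=-2 .
\]
The bracket is at least $\frac12$. By \eqref{Xi}, it follows that $-6\le r\partial_r\log(\tau\Xi)\le0$. The function $1-(1+t)^{-1/2}$ is concave and vanishes at $0$. So
\begin{equation}\label{dr}
0\le-r\,\partial_r\theta\le6\,\theta .
\end{equation}

\smallskip\noindent
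\emph{Dependence on $b$.} Fix $r$ and use $R$ as the parameter. By \eqref{tau},
\[
\partial_R\log\tau=-\frac{(1+\tau)(1+R)}R,\qquad\partial_R(b^2)=\frac{R\,(2+\tau(1+R))}{1+\tau}.
\]
Since $\partial_R\log\Xi\le\frac1{1+R}\le\frac{1+R}{4R}$, we obtain
\[
-\partial_R\theta\ge\frac{3(1+\tau)(1+R)}{4R}\,I,\qquad I=\int_0^{\pi/2}\frac{\tau\Xi}{(1+\tau\Xi)^{3/2}}\,d\alpha .
\]
So $\theta$ decreases strictly from $\pi$ to $0$ as $b$ increases, and \eqref{kernel} is well defined. By \eqref{angle2}, both $\theta$ and $\pi-\theta$ are at least $I$. Hence $\sin\theta\ge cI$.

Now let $q\ge q_0>0$, and let constants depend on $q_0$. Then $\tau(1+R)\ge c$ by \eqref{small}. Put $\alpha_0=\min(1,\sqrt\tau)$. On $[\alpha_0/2,\alpha_0]$ we have $\tau\Xi\asymp1+\tau$, so $I\ge c\sqrt\tau/(1+\tau)$. Therefore
\[
\frac Br=\frac{\partial_R(b^2)}{2\sin\theta\,|\partial_R\theta|}\le\frac{CR^2\tau}{(1+\tau)^2I^2}\le CR^2 .
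\]
By \eqref{tau} we also have $(1+R)U(R)\ge cr^2$, which gives $R\le C\ell(r)(1+r)^{-2}$. Thus
\begin{equation}\label{large}
B\le C(q_0)\,\nu_0(r)\,\ell(r)^2\qquad\text{where }q\ge q_0 .
\end{equation}

\subsection{The decomposition of the kernel}

\begin{proof}[Proof of Lemma \ref{L-kernel}]
For functions of $\theta$, integration against $B\,d\sigma$ is integration against $2\pi r\,b\,db$. Since $\theta\le Cq$,
\[
\int B\,r\theta\,d\sigma\le C\int B\,rq\,d\sigma=C\int_0^\infty(1+b)e^{-b}db .
\]
This is \eqref{K0}.

Choose $q_0\le\frac18$ so that $q\le2q_0$ implies $\theta\le\theta_0$. Fix a smooth function $0\le\omega_0\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
B^\varepsilon=\frac q{q+\varepsilon}B,\qquad\omega=\omega_0\Big(\frac q{q_0}\Big)\frac q{q+\varepsilon},\qquad B_2=\omega B,\qquad B_1=B^\varepsilon-B_2 .
\]
The bound on $B_1$ follows from \eqref{large}.

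At fixed $r$ we have $\frac b{1+b}e^b=(qr^2)^{-1}$. Hence
\[
b\,|db|\asymp\frac{b^2}{1+b}\frac{dq}q,\qquad\frac b{1+b}\asymp\min\Big(1,\frac1{qr^2}\Big),\qquad b\le C\log\Big(2+\frac1{qr^2}\Big).
\]
So $\int_{q\le1}Bq^\delta d\sigma\le C_\delta\,r\ell(r)$, which completes \eqref{K1}. Since $\omega\le q/\varepsilon$, we also get $\int B_2d\sigma\le C\varepsilon^{-1}\min(r\ell(r),r^{-1})$. Thus the total rate of $B^\varepsilon$ is bounded.

By \eqref{small}, for $q_1\le\frac12$ and with absolute constants,
\begin{equation}\label{Jq}
\int_{q\le q_1}B^\varepsilon\theta^2d\sigma\asymp r\int_0^{q_1}j(q)\,dq,\qquad j(q)=\frac{q^2}{q+\varepsilon}\min\Big(1,\frac1{q^2r^4}\Big).
\end{equation}
Taking $q_1=q_0$ and $q_1=2q_0$ gives \eqref{K2}.

It remains to prove \eqref{K3}. By rotation invariance, $\phi$ may be replaced by its spherical mean about $v_*$. For fixed $b$, \eqref{dr} shows that $r\mapsto\tilde r=|v'-v_*|=r\cos(\theta(b,r)/2)$ is an increasing diffeomorphism of $(0,\infty)$. Changing variables in the term with $\phi'$ gives the identity in \eqref{K3}, with
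\[
S(\tilde r)=2\pi\int_0^\infty\Big(\frac{r^3\,\omega(b,r)}{\tilde r^2\,\partial_r\tilde r}-\tilde r\,\omega(b,\tilde r)\Big)\,b\,db .
\]
The integrand vanishes unless $q(b,r)\le2q_0$. In that case $\theta=\theta(b,r)\le\min(1,\theta(b,\tilde r))$ and $q(b,r)\le q(b,\tilde r)\le4q_0$. By \eqref{dr}, the quantities $r/\tilde r$, $1/\partial_r\tilde r$ and $q(b,\tilde r)/q(b,r)$ are all $1+O(\theta^2)$. Also $|q\,\partial_q\omega|\le Cq/(q+\varepsilon)$. So, with an absolute constant,
\[
|S(r)|\le C\int_{q\le4q_0}B^\varepsilon(r,\theta)\,\theta^2d\sigma .
\]
Since $j(4q)\le16j(q)$, \eqref{Jq} bounds the right side by $C_0\nu(r)$ with $C_0$ absolute.
\end{proof}

The upper bound in \eqref{logsq} follows from \eqref{K1} and \eqref{K2}. For the lower bound, which the proof does not use, let $r$ be small and $b\le\log(1/r)$. Then $U(R)\le r^2$ forces $R\ge\frac32b$, so $\tau\ge1$ and $\theta\ge c$.

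\subsection{Classical inequalities}
The Legendre polynomials satisfy
\begin{equation}\label{Leg}
1-P_n(\cos\alpha)^2\ge c\min(1,n^2\alpha^2),\qquad n\ge1,\quad0<\alpha\le\tfrac12 .
\end{equation}
For $n\alpha\ge1$ this follows from Bernstein's inequality $P_n(\cos\alpha)^2\le2/(\pi n\sin\alpha)$, see \cite[Theorem 7.3.3]{Sz}. For $n\alpha\le1$, use the expansion $P_n(\cos\alpha)=\sum_{j=0}^np_j\cos((n-2j)\alpha)$. Here $p_j\ge0$, $\sum p_j=1$ and $\sum p_j(n-2j)^2=n(n+1)/2$. It gives $0\le P_n(\cos\alpha)\le1-cn^2\alpha^2$.

The mean $A_{e,\varrho}$ is the Fourier multiplier $J_0(\varrho|\eta\times e|)$, where $J_0$ is the Bessel function. We have $J_0(t)^2\le\min(1,C/t)$, and $|\eta\times e|^{-1}$ is integrable in $e$. Hence
\begin{equation}\label{circ}
\int_{\Sp}\|A_{e,\varrho}g\|_{H^m}^2\,de\le C(1+\varrho^{-1})\|\jb{D_v}^{-1/2}g\|_{H^m}^2 .
\end{equation}
The Fourier transform of a smooth density on $\Sp$ is $O(\jb\eta^{-1})$. Applying this to the finitely many spherical harmonics in the range of $\Pi_<$ gives
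\begin{equation}\label{sph}
\int_{\R^3}\|\Pi_<h(v_*+r\,\cdot)\|_{L^2(\Sp)}^2\,dv_*\le C(1+r^{-1})\|\jb{D_v}^{-1/2}h\|_{L^2}^2 .
\end{equation}
Finally, the Gagliardo--Nirenberg inequality on $\T\times\R^3$ reads
\begin{equation}\label{GN}
\|\partial^\beta g\|_{L^{2m/|\beta|}}\le C\|g\|_{L^\infty}^{1-|\beta|/m}\|g\|_{H^m}^{|\beta|/m},\qquad0\le|\beta|\le m .
\end{equation}

\end{document}
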